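\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,url}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Scale invariant gradient estimate]{Scale Invariant Gradient Estimate
for $p$-harmonic functions on Cocompact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For positive $p$-harmonic functions on a Riemannian manifold with cocompact
isometry group, we prove that the Cheng-Yau estimate holds without a
curvature term if and only if the volume growth is polynomial. On coverings
of closed manifolds with almost nonnegative Ricci curvature the constant
depends only on the dimension and $p$. The proof compares a solution with its
translates. It also gives the uniform Lipschitz estimate for degenerate
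equations of $p$-Laplace type with periodic, quasi-periodic or multiscale
coefficients, with no Diophantine condition and no separation of scales.
\end{abstract}

\maketitle

\section{Introduction}

Gradient estimates are a basic link between the geometry of a manifold and
the functions it carries. The model result is due to Cheng and Yau \cite{CY}
for harmonic functions. Kotschwar and Ni \cite{KN} extended it to
$p$-harmonic functions under a sectional curvature bound, and Wang and Zhang
\cite{WZ} under a Ricci bound:

\medskip
\emph{Theorem A (Cheng-Yau, Wang-Zhang) Let $M^n$ be complete with
$\mathrm{Ric}\geq -(n-1)\kappa$, $\kappa\ge0$, and let $1<p<\infty$. Every
positive $p$-harmonic function $v$ on $B(o,R)$ satisfies
$|\nabla v|/v\leq C_{p,n}(1+\sqrt{\kappa}R)/R$ on $B(o,R/2)$.}
\medskip

For $\kappa=0$ this is the scale invariant estimate
\begin{equation}
\sup_{B(o,R/2)}\frac{|\nabla v|}{v}\leq \frac{C}{R},\qquad C\text{ independent
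of }o,\ R,\ v.  \label{CY}
\end{equation}
For $\kappa>0$ the bound in Theorem A does not decay as $R\to\infty$, and on
hyperbolic space nothing better is true. But the Bochner formula, on which the
proofs rest, does not distinguish hyperbolic space from a slightly curved
periodic metric on $\mathbb{R}^n$. It is therefore natural to ask what
decides (\ref{CY}) when the Ricci curvature is allowed to be negative. Volume
doubling and a Poincar\'e inequality give the Harnack inequality \cite{RSV},
but this yields only H\"older continuity at large scales.

For $p=2$ much is known in the presence of symmetry. Avellaneda and Lin
\cite{AL} proved the Lipschitz estimate for periodic operators on
$\mathbb{R}^n$. Alexopoulos \cite{Al} treated Lie groups of polynomial growth,
and Dungey \cite{Du} treated coverings with deck group of polynomial growth;
see also \cite{CJKS}. These proofs use correctors or the heat semigroup. For
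$p\neq2$ the homogenization argument meets a real obstacle. It requires
$C^{1,\alpha}$ estimates for the homogenized equation, which is strictly
monotone but is not known to have the ellipticity of the $p$-Laplacian. Strict
monotonicity alone does not give $C^1$ regularity \cite{Mo}. For periodic
equations on $\mathbb{R}^n$, Koch and Sch\"affner \cite{KoS} obtained uniform
gradient bounds in every Lebesgue space of finite exponent, and Lipschitz
bounds when the equation is nondegenerate. To our knowledge (\ref{CY}) was open
for $p\ne2$ even for periodic metrics on $\mathbb{R}^n$.

We call a complete connected manifold \emph{cocompact} if its quotient by its
isometry group is compact. Homogeneous spaces and regular coverings of closed
manifolds are examples. Our main result answers the question for this class.

\begin{thm}
\label{main} Let $M$ be a cocompact Riemannian manifold and $1<p<\infty$. Then
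(\ref{CY}) holds for positive $p$-harmonic functions on the balls of $M$ if and
only if $M$ has polynomial volume growth.
\end{thm}

By Gromov's theorem \cite{Gr}, a regular covering of a closed manifold thus
satisfies (\ref{CY}) exactly when its deck group is virtually nilpotent. This is
the case if the base has almost nonnegative Ricci curvature \cite{KW}. We show
that the curvature term of Theorem A can then be removed with a universal
constant. This appears to be new also for $p=2$.

\begin{thm}
\label{almost} There is $\varepsilon(n)>0$ with the following property. If
$M_0^n$ is closed and
$\mathrm{Ric}\cdot\mathrm{diam}(M_0)^2\geq-(n-1)\varepsilon(n)$, then (\ref{CY})
holds on every Riemannian covering of $M_0$, for every $1<p<\infty$, with $C$
depending only on $n$ and $p$.
\end{thm}

Both theorems follow from a Lipschitz estimate for equations
$\mathrm{div}\,A(x,\nabla u)=0$ that are only approximately invariant under a
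group (Theorem \ref{lip}). We assume that $A$ is measurable in $x$, continuous
in $\xi$, and that for some $K\geq 2$ and $q\geq\max(p,2)$
\begin{equation}
\begin{gathered}
|A(x,\xi)|\leq K|\xi|^{p-1},\\
\langle A(x,\xi)-A(x,\zeta),\xi-\zeta\rangle\geq
K^{-1}(|\xi|+|\zeta|)^{p-q}|\xi-\zeta|^{q}.
\end{gathered}
\label{str}
\end{equation}
The $p$-Laplacian satisfies this with $q=\max(p,2)$. In Euclidean space we
obtain the following.

\begin{thm}
\label{hom} Let $A(y,\xi)$, $y\in\mathbb{R}^m$, $\xi\in\mathbb{R}^n$, be
$\mathbb{Z}^m$-periodic in $y$ and satisfy (\ref{str}).

(a) Suppose $|A(y,\xi)-A(y',\xi)|\leq K|y-y'|^{\theta}|\xi|^{p-1}$ with
$0<\theta\leq1$. For every linear map $\Lambda:\mathbb{R}^n\to\mathbb{R}^m$, every
weak solution of $\mathrm{div}\,A(\Lambda x,\nabla u)=0$ in $B_1$ satisfies
\begin{equation*}
\Vert\nabla u\Vert_{L^\infty(B_{1/2})}\leq C\Vert\nabla u\Vert_{L^p(B_1)},
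\end{equation*}
where $C=C(n,m,p,q,K,\theta)$ does not depend on $\Lambda$.

(b) Suppose $m=n$, with $A$ merely measurable in $y$. Every weak solution of
$\mathrm{div}\,A(x/\epsilon,\nabla u)=0$ in $B_1$ satisfies
\begin{equation*}
r^{-n}\int_{B_r}|\nabla u|^p\leq C(n,p,q,K)\int_{B_1}|\nabla u|^p\quad
\text{for }\epsilon\leq r\leq1.
\end{equation*}
\end{thm}

Part (b) is the Avellaneda-Lin estimate for degenerate equations. Part (a)
covers quasi-periodic coefficients with arbitrary frequencies, and multiscale
coefficients, $\Lambda x=(x/\epsilon_1,\dots,x/\epsilon_l)$, with arbitrary
$\epsilon_i$. As far as we know it is new even for linear equations. There the
Lipschitz estimate was proved under a quantitative almost periodicity condition
by Armstrong and Shen \cite{AS}, and for separated scales by Niu, Shen and Xu
\cite{NSX}. Without such conditions Niu and Zhuge \cite{NZ} proved
Calder\'on-Zygmund estimates, and Lipschitz estimates on certain ranges of
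scales.

The proof has three ingredients, and uses no correctors. If $g$ is a symmetry
and $w=u\circ g-u$, then $w(x)+w(gx)=u(g^2x)-u(x)$. So at one of two nearby
points, $w$ is at most half of an increment of $u$ over twice the distance. The
first ingredient, in section two, is a maximum principle which turns a bound at
some point of every small ball into a bound at a prescribed point, with a small
error. The second is an induction along the lower central series, which deals
with the fact that $g$ moves distant points very far. The third is a count of
the scales at which approximate symmetries are scarce. Together they show, in
section three, that halving the distance halves the increments of $u$, up to
summable errors. The geometric theorems are deduced in section four.

Several of the underlying ideas are old. Comparison with translates goes back to
the Hilbert-Haar theory, and was used for periodic equations by Moser and Struwe
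\cite{MS}. The iteration over level sets is modelled on De Giorgi's. Induction
through the centre is familiar from harmonic functions on nilpotent groups
\cite{Ma}, and approximate periods found by the pigeonhole principle are used in
\cite{NZ}.

Applying (\ref{CY}) to $u-\inf_{B(o,R)}u+1$ and letting $R\to\infty$ gives a
Liouville theorem.

\medskip
\emph{Let $u$ be $p$-harmonic on a cocompact manifold of polynomial growth, and
let $r$ be the distance to a point. If $u\geq-C(1+r)$, then $\nabla u$ is bounded.
If $u\geq-o(r)$, then $u$ is constant.}
\medskip

We make no claim about the constants as $p\to1$. The constants in Theorem
\ref{almost} come from the structure theory of approximate groups and are not
explicit.

\section{A maximum principle for the difference of two solutions}

Let $M$ be a complete connected Riemannian manifold. We write $V(x,r)$ for the
volume of $B(x,r)$ and $(f)_B$ for the mean of $f$ over $B$. In this section and
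the next we assume that for all balls $B=B(x,r)$ and all smooth $f$
\begin{gather}
V(x,2r)\leq KV(x,r),  \label{D}\\
\left(|f-(f)_B|\right)_B\leq Kr\left(|\nabla f|\right)_B.  \label{P}
\end{gather}
Thus $V(x,R)\leq K(R/r)^QV(x,r)$ for $r\leq R$, where $Q=\log_2K$.

A \emph{field} is a map $A(x,\cdot):T_xM\to T_xM$ satisfying (\ref{str}). A
\emph{solution} is a weak solution $u\in W^{1,p}_{loc}$ of
$\mathrm{div}\,A(x,\nabla u)=0$. If $\lambda\neq0$, then $\lambda u$ is a solution
for the field $|\lambda|^{p-2}\lambda A(x,\xi/\lambda)$, which has the same
constants. The hypotheses are likewise preserved by rescaling the metric. In this
section $C,c$ and all exponents depend only on $p,q,K$.

Solutions are quasiminimizers of the $p$-energy. By the De Giorgi theory under
(\ref{D}) and (\ref{P}) (see \cite{KiS}) they are continuous, and there is
$\alpha\in(0,1)$ such that a solution in $B(x,2r)$ satisfies
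\begin{gather}
\left(|\nabla u|^p\right)_{B(x,r)}^{1/p}\leq\frac Cr\osc_{B(x,2r)}u,\qquad
\osc_{B(x,r)}u\leq Cr\left(|\nabla u|^p\right)_{B(x,2r)}^{1/p},  \label{cacc}\\
\osc_{B(x,\rho)}u\leq C(\rho/r)^\alpha\osc_{B(x,2r)}u\quad(0<\rho\leq2r),
\label{hold}\\
\sup_{B(x,r)}u\leq C\inf_{B(x,r)}u\quad\text{if }u>0.  \label{harn}
\end{gather}

\begin{lem}
\label{max} There is $\gamma\in(0,1)$ with the following property. Let $R\geq2$
and $r,\omega>0$. Let $u_1,u_2$ be solutions in $B(o,Rr)$ for fields $A_1,A_2$ with
$|A_1-A_2|\leq R^{-1}|\xi|^{p-1}$. Suppose that

(a) $|u_i(x)-u_i(y)|\leq\omega$ for $i=1,2$ whenever $x,y\in B(o,Rr)$ and
$d(x,y)\leq r$;

(b) for each $x\in B(o,Rr/2)$, the ball $B(x,r)$ contains a point where
$u_1-u_2\leq\tau$.

\noindent Then $u_1(o)-u_2(o)\leq\tau+CR^{-\gamma}\omega$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{max}:} We may take $r=\omega=1$ and $\tau=0$.
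Put $w=u_1-u_2$. By (a) and (b) we have $w(o)\leq2$, so we may assume $R$ is large.
Set
\begin{equation*}
H=|\nabla u_1|+|\nabla u_2|,\qquad
I=\langle A_2(x,\nabla u_1)-A_2(x,\nabla u_2),\nabla w\rangle\geq0.
\end{equation*}
By (\ref{str}),
\begin{equation}
|\nabla w|\leq CI^{1/q}H^{1-p/q}.  \label{mono}
\end{equation}
Let $\{x_i\}$ be a maximal $1$-separated subset of $B(o,R/2)$ and $B_i=B(x_i,1)$.
The $B_i$ cover $B(o,R/2)$, and the balls $2B_i$ have bounded overlap. By (a),
(\ref{cacc}) and (\ref{hold}),
\begin{equation}
(H^p)_{2B_i}\leq C,\qquad|w(x)-w(y)|\leq Cd(x,y)^\alpha\quad\text{on }2B_i.
\label{unit}
\end{equation}
We measure the level sets of $w$ by
\begin{equation*}
\mu(t,\rho)=\sum\Big\{\vol B_i:\ d(o,x_i)<\rho,\ \sup_{B_i}w>t\Big\}.
\end{equation*}
Fix an integer $J>2Q$, and let $h=R/(4J)$ and $b=q(1+Q/\alpha)$. We claim that
\begin{equation}
\mu(t+2\delta,\rho)\leq\frac{C}{\delta^bR}\,\mu(t,\rho+h)  \label{count}
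\end{equation}
whenever $0<\delta\leq1$, $t\geq\delta$ and $1\le\rho\leq R/2-h$.

Let $\psi=\min\{(w-t)^+,\delta\}$ and $E=\{t<w<t+\delta\}$. Choose a Lipschitz
cut-off function $0\le\eta\le1$ which equals $1$ on $B(o,\rho+2)$, vanishes outside
$B(o,\rho+h-1)$, and has $|\nabla\eta|\leq C/R$. Testing both equations with
$\eta\psi$ and subtracting, we get
\begin{align}
\int_E\eta I&=-\int\psi\langle A_1(x,\nabla u_1)-A_2(x,\nabla u_2),\nabla\eta\rangle
\notag\\
&\qquad-\int_E\eta\langle A_1(x,\nabla u_1)-A_2(x,\nabla u_1),\nabla w\rangle \notag\\
&\leq\frac CR\int_{\{w>t\}\cap B(o,\rho+h-1)}(H^{p-1}+H^p)\leq\frac CR\,\mu(t,\rho+h).
\label{upper}
\end{align}
The last step uses (\ref{unit}).

Now let $B_i$ be counted in $\mu(t+2\delta,\rho)$. It contains a point $y$ with
$w(y)>t+2\delta$ and, by (b), a point $y'$ with $w(y')\leq0$. By (\ref{unit}), with
$\sigma=c\delta^{1/\alpha}\leq1$ we have $\psi=\delta$ on $B(y,\sigma)$ and $\psi=0$
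on $B(y',\sigma)$. Both balls lie in $2B_i$ and have volume at least
$c\sigma^Q\vol(2B_i)$. Hence (\ref{P}), (\ref{mono}) and H\"older's inequality give
\begin{equation*}
c\,\delta^{1+Q/\alpha}\leq(|\nabla\psi|)_{2B_i}\leq
C(I\chi_E)_{2B_i}^{1/q}\Big(H^{\frac{q-p}{q-1}}\Big)_{2B_i}^{1-1/q}
\leq C(I\chi_E)_{2B_i}^{1/q},
\end{equation*}
since $\frac{q-p}{q-1}\leq p$. Thus $\int_{E\cap2B_i}I\geq c\,\delta^b\vol B_i$. As
$\eta=1$ on $2B_i$, summing over $i$ and using (\ref{upper}) proves (\ref{count}).

Take $\delta=R^{-1/(2b)}$ and apply (\ref{count}) $J$ times:
\begin{equation*}
\mu((2J+1)\delta,1)\leq CR^{-J/2}V(o,R)\leq CR^{Q-J/2}V(o,1).
\end{equation*}
If $w(o)>(2J+1)\delta$, the left side counts a ball containing $o$, so it is at
least $cV(o,1)$. This is impossible for large $R$. The lemma follows with
$\gamma=1/(2b)$. $\Box$

\section{The Lipschitz estimate}

Let $G$ be a group of isometries of $M$. Fix $o\in M$ and put $|g|=d(o,go)$. Suppose
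$G$ also carries a function $\Vert\cdot\Vert\geq0$, possibly identically zero, with
\begin{equation*}
\Vert e\Vert=0,\qquad\Vert g^{-1}\Vert=\Vert g\Vert=\Vert hgh^{-1}\Vert,\qquad
\Vert gh\Vert\leq\Vert g\Vert+\Vert h\Vert.
\end{equation*}
We write $G(\rho)=\{|g|\leq\rho\}$ and $P(\delta)=\{\Vert g\Vert\leq\delta\}$. A subset
of $G$ is \emph{$\delta$-separated} if $\Vert g^{-1}h\Vert>\delta$ for any two of its
elements. Commutators are defined by $[a,b]=a^{-1}b^{-1}ab$, $[a_1]=a_1$ and
$[a_1,\dots,a_j]=[[a_1,\dots,a_{j-1}],a_j]$. The last is a word of length at most
$3^j$ in its entries. If $u$ is a solution for $A$, then $u\circ g$ is a solution for
the pulled back field $g^*A$.

We make the following assumptions, for some integer $s\geq1$ and all $\rho>0$,
$0<\delta\leq1$.

\begin{itemize}
\item[(G1)] Every point of $M$ is within distance $K$ of the orbit $Go$.
\item[(G2)] Every $\delta$-separated set has at most $K\delta^{-K}$ elements.
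\item[(G3)] $|[a_1,\dots,a_{s+1}]|\leq K(1+\delta^{1/K}\rho)$ whenever all
$a_i\in G(\rho)\cap P(\delta)$.
\item[(G4)] $|g^*A-A|\leq\Vert g\Vert\,|\xi|^{p-1}$ for all $g\in G$.
\end{itemize}

Since $\Vert\cdot\Vert$ is invariant under conjugation, (G4) is preserved when $u$ is
replaced by $\lambda\,u\circ g$. From now on constants may also depend on $s$.

\begin{thm}
\label{lip} Assume (\ref{D}), (\ref{P}) and (G1)--(G4). Every solution $u$ in a ball
$B(x,R)$ satisfies
\begin{equation*}
|u(y)-u(z)|\leq C\,\frac{1+d(y,z)}{R}\osc_{B(x,R)}u\qquad\text{for }y,z\in B(x,R/2),
\end{equation*}
where $C=C(p,q,K,s)$.
\end{thm}

Fix a power of two $T_0>2\cdot3^{s+1}$. We call a pair $(r,T)$ \emph{regular} if
$r\geq T\geq T_0$ and
\begin{equation}
G(Tr)\subset P(1/T)\,G(r/T).  \label{reg}
\end{equation}
For such a pair, (G1) and (\ref{reg}) show that
\begin{equation}
d\big(y,P(1/T)o\big)\leq(K+1)r/T\qquad\text{for }y\in B(o,Tr-K),  \label{dense}
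\end{equation}
and that this bound is achieved by some point of $P(1/T)o$. We first show that
(\ref{reg}) rarely fails.

\begin{lem}
\label{bad} Let $r_0>0$ and $T\geq T_0$. Then (\ref{reg}) fails for at most
$C(\log T)^2$ of the numbers $r=2^{-k}r_0$, $k\in\mathbb{Z}$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{bad}:} Let $\delta=1/T$, and let $N(\rho)$ be the
largest cardinality of a $\delta$-separated subset of $G(\rho)$. It is nondecreasing,
and $1\leq N(\rho)\leq KT^K$ by (G2).

Suppose that $g\in G(Tr)$ does not belong to $P(\delta)G(r/T)$. Let
$X\subset G(r/2T)$ be $\delta$-separated. If $\Vert x^{-1}gx'\Vert\leq\delta$ for some
$x,x'\in X$, then $gx'x^{-1}\in P(\delta)$ by conjugation, and
$g=(gx'x^{-1})(xx'^{-1})\in P(\delta)G(r/T)$. This is a contradiction. So $X$ and $gX$
are disjoint, and their union is $\delta$-separated. Therefore
\begin{equation*}
N(2Tr)\geq2N(r/2T).
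\end{equation*}
It follows that a set of values of $r$ violating (\ref{reg}), with consecutive ratios
at least $4T^2$, has at most $\log_2(KT^K)$ elements. The numbers $2^{-k}r_0$ split into
at most $C\log T$ sequences with such ratios. $\Box$

\bigskip

The next lemma is the main step. It is essential that the leading constant is exactly
$\frac12$.

\begin{lem}
\label{half} There is $\beta>0$ with the following property. Let $(r,T)$ be regular,
and let $u$ be a solution in $B(y,2Tr)$ whose values at points at distance at most $2r$
differ by at most $\omega$. Then
\begin{equation*}
|u(y)-u(z)|\leq\Big(\frac12+CT^{-\beta}\Big)\omega\qquad\text{whenever }d(y,z)\leq r.
\end{equation*}
\end{lem}

\noindent\textbf{Proof of Lemma \ref{half}:} For a regular pair, let $\mathcal{U}(r,T)$
be the set of functions $u$ on $B(o,Tr)$ which are solutions for some field satisfying
(G4), and whose values at points at distance at most $2r$ differ by at most $1$. Write
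$U(x)=u(xo)$ for $x\in G$. Let $\mathcal{C}_j(r,T)$ be the set of commutators
$[a_1,\dots,a_j]$ with all $a_i\in G(r)\cap P(1/T)$. For $1\leq j\leq s+1$ and
$T\geq T_0$ define
\begin{equation*}
m_j(T)=\sup\{|U(c)-U(e)|:\ (r,T)\text{ regular},\ u\in\mathcal{U}(r,T),\
c\in\mathcal{C}_j(r,T)\},
\end{equation*}
with $\sup\emptyset=0$. Since $|c|\leq3^jr$, we have $m_j(T)\leq C$.

Let $u\in\mathcal{U}(r,T)$, and let $\lambda$ be a positive integer with
$T/4\lambda\geq T_0$. Then $(\lambda r,T/4\lambda)$ is regular. A minimal geodesic
between points of $B(o,Tr/2)$ stays in $B(o,Tr)$. Cutting such geodesics into $\lambda$
pieces, we see that $\lambda^{-1}u\circ x\in\mathcal{U}(\lambda r,T/4\lambda)$ for
$|x|\leq Tr/4$. Hence
\begin{equation}
|U(xc)-U(x)|\leq\lambda\,m_j(T/4\lambda)\quad\text{for }|x|\leq Tr/4,\
c\in\mathcal{C}_j(\lambda r,T/4\lambda).  \label{scale}
\end{equation}
We prove by downward induction on $j$ that there are $\beta_j\in(0,1)$ with
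\begin{equation}
m_j(T)\leq CT^{-\beta_j}\quad(2\leq j\leq s+1),\qquad m_1(T)\leq\frac12+CT^{-\beta_1}.
\label{ind}
\end{equation}
It suffices to consider large $T$. If $c\in\mathcal{C}_{s+1}(r,T)$, then
$|c|\leq2KT^{-1/K}r$ by (G3) and $r\geq T$. So (\ref{hold}) gives (\ref{ind}) for
$j=s+1$, with $\beta_{s+1}=\alpha/K$.

Now let $j\leq s$, and assume (\ref{ind}) for $j+1$. Put
\begin{equation*}
\lambda=\lfloor T^{\beta_{j+1}/4}\rfloor,\qquad\epsilon=T^{-\beta_{j+1}/2},\qquad
\mathcal{C}'=\mathcal{C}_{j+1}(\lambda r,T/4\lambda).
\end{equation*}
Let $u\in\mathcal{U}(r,T)$ and $c=[a_1,\dots,a_j]\in\mathcal{C}_j(r,T)$. By
(\ref{scale}),
\begin{equation}
|U(xc')-U(x)|\leq C\epsilon\qquad\text{for }|x|\leq Tr/4,\ c'\in\mathcal{C}'.
\label{negl}
\end{equation}

In the free group on $j$ letters, the $j$-fold commutator is multiplicative in each
entry modulo the $(j+1)$-st term of the lower central series. That subgroup is generated
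by $(j+1)$-fold commutators. Hence there is a fixed identity
\begin{equation*}
c^{2^j}=[a_1^2,\dots,a_j^2]\,z_1^{\pm1}\cdots z_l^{\pm1},
\end{equation*}
where each $z_i$ is a $(j+1)$-fold commutator of words in $a_1,\dots,a_j$. The number $l$
and the lengths of these words are bounded in terms of $s$. Thus $z_i\in\mathcal{C}'$ for
large $T$, and (\ref{negl}) gives
\begin{equation}
U(xc^{2^j})-U(x)\leq M_j+C\epsilon\qquad\text{for }|x|\leq\lambda r.  \label{power}
\end{equation}
Here $M_j$ is a bound for $U(x[a_1^2,\dots,a_j^2])-U(x)$. We take $M_1=1$, since
$|a_1^2|\leq2r$. For $j\geq2$ we take $M_j=2m_j(T/8)$, by (\ref{scale}) with $2$ in place
of $\lambda$.

Let $w=u\circ c-u$ and $y'\in B(o,\lambda r/4)$. By (\ref{dense}) there is $x\in P(1/T)$
with $d(y',xo)<r$. Put $x_i=xc^i$ for $0\leq i\leq2^j$. For large $T$ we have
$|x_i|\leq\lambda r$ and $\Vert x_i\Vert\leq(1+6^s)/T\leq4\lambda/T$. So
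$[c,x_i]\in\mathcal{C}'$. For $i<2^j$ we have $cx_i=x_{i+1}[c,x_i]$, and (\ref{negl})
yields
\begin{equation*}
w(x_io)=U(cx_i)-U(x_i)\leq U(x_{i+1})-U(x_i)+C\epsilon.
\end{equation*}
Sum over $0\leq i<2^j$ and use (\ref{power}). For at least one $i$ we obtain
\begin{equation*}
w(x_io)\leq2^{-j}M_j+C\epsilon,\qquad d(y',x_io)<7^sr.
\end{equation*}

We can therefore apply Lemma \ref{max} to $u\circ c$ and $u$ on $B(o,\lambda r/4)$, with
$7^sr$ in place of $r$, with $\omega=7^s$ and $R=\lambda/(4\cdot7^s)$. The condition on
the fields holds by (G4), because $\Vert c\Vert\leq3^s/T\leq1/R$. We conclude that
\begin{equation*}
U(c)-U(e)=w(o)\leq2^{-j}M_j+C\epsilon+C\lambda^{-\gamma}.
\end{equation*}
The same holds for $-u$. Thus, with $\beta_j=\gamma\beta_{j+1}/4<1/4$,
\begin{equation*}
m_j(T)\leq2^{-j}M_j+CT^{-\beta_j}.
\end{equation*}
For $j=1$ this is (\ref{ind}). For $j\geq2$ it gives
\begin{equation*}
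T^{\beta_j}m_j(T)\leq2^{-1/4}(T/8)^{\beta_j}m_j(T/8)+C
\end{equation*}
for all large $T$. Since $m_j$ is bounded, so is $T^{\beta_j}m_j(T)$. This completes the
induction.

To prove the lemma we may assume that $\omega=1$ and $T$ is large. After composing $u$
with an element of $G$ we may also assume $d(y,o)\leq K$. Then $u\in\mathcal{U}(r,T)$.
Choose $z'$ on a minimal geodesic from $y$ to $z$ with
\begin{equation*}
d(z',z)\leq(2K+1)r/T,\qquad d(y,z')\leq r-(2K+1)r/T.
\end{equation*}
By (\ref{dense}) there is $a\in P(1/T)$ with $d(z',ao)\leq(K+1)r/T$. As $K\leq Kr/T$, we
have $|a|\leq r$, so $a\in\mathcal{C}_1(r,T)$. The distances $d(y,o)$ and $d(z,ao)$ are at
most $Cr/T$. Hence (\ref{hold}) gives
\begin{equation*}
|u(y)-u(z)|\leq m_1(T)+CT^{-\alpha},
\end{equation*}
and the lemma follows from (\ref{ind}). $\Box$

\bigskip

\noindent\textbf{Proof of Theorem \ref{lip}:} Let $r_k=2^{-k}R/10$. We consider only those
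$k\geq0$ with $r_k\geq1$. Put $\rho_0=R$ and $\rho_k=\rho_{k-1}-2^{1-k/2}r_0$. Then
$\rho_k>R/2$. Define
\begin{equation*}
\omega_k=\sup\{|u(y)-u(z)|:\ y,z\in B(x,\rho_k),\ d(y,z)\leq r_k\}.
\end{equation*}
For $k\geq1$ let $T_k$ be the largest power of two $T\leq2^{k/2}$ such that $(r_k,T)$ is
regular, and let $T_k=1$ if there is none. If $y\in B(x,\rho_k)$, then
$B(y,2T_kr_k)\subset B(x,\rho_{k-1})$. Lemma \ref{half} gives
\begin{equation}
\omega_k\leq\frac12\left(1+CT_k^{-\beta}\right)\omega_{k-1}.  \label{rec}
\end{equation}
This is trivially true also when $T_k=1$.

Let $T\geq T_0$ be a power of two. If $T_k<T$, then $2^{k/2}<T$, or $1\leq r_k<T$, or
(\ref{reg}) fails for $(r_k,T)$. By Lemma \ref{bad} there are at most $C(\log T)^2$ such
$k$. Consequently
\begin{equation*}
\sum_kT_k^{-\beta}\leq C\sum_{i\geq0}(i+1)^22^{-i\beta}\leq C,
\end{equation*}
and (\ref{rec}) gives $\omega_k\leq C2^{-k}\osc_{B(x,R)}u$.

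If $1+d(y,z)>r_0$, the theorem is trivial. Otherwise use the largest $k$ with
$r_k\geq1+d(y,z)$. $\Box$

\bigskip

\noindent\textbf{Proof of Theorem \ref{hom}:} For (a) let $G=\mathbb{R}^n$ act by
translations, and set
\begin{equation*}
s=1,\qquad\Vert g\Vert=K\,\mathrm{dist}(\Lambda g,\mathbb{Z}^m)^\theta.
\end{equation*}
Conditions (G1), (G3) and (G4) are clear. The map $\Lambda$ sends a $\delta$-separated set
injectively to a $(\delta/K)^{1/\theta}$-separated subset of $\mathbb{R}^m/\mathbb{Z}^m$.
So (G2) holds with a constant independent of $\Lambda$. Apply Theorem \ref{lip} to
$u(\epsilon x)/\epsilon$, which solves the equation with $\epsilon\Lambda$ in place of
$\Lambda$. We get
\begin{equation}
|u(y)-u(z)|\leq C(\epsilon+|y-z|)\osc_{B_{1/2}}u\qquad\text{for }y,z\in B_{1/4}.
\label{eps}
\end{equation}
Now let $\epsilon\to0$, and use (\ref{cacc}) and a covering argument.

For (b) take $G=\mathbb{Z}^n$ and $\Vert\cdot\Vert\equiv0$. Then (\ref{eps}) holds for the
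given $\epsilon$. With (\ref{cacc}) this proves the estimate for $\epsilon\leq r\leq1/8$.
For $r>1/8$ it is trivial. $\Box$

\section{The gradient estimate on cocompact manifolds}

We now take $A(x,\xi)=|\xi|^{p-2}\xi$, for which (G4) always holds. Assume
$\mathrm{Ric}\geq-(n-1)\kappa$. Theorem A is needed only on balls of bounded radius.

\begin{lem}
\label{point} If (\ref{D}), (\ref{P}) and (G1)--(G3) hold, then (\ref{CY}) holds with
$C=C(n,p,\kappa,K,s)$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{point}:} For $R\leq16$ use Theorem A. Let $R>16$ and
$x\in B(o,R/2)$. By (\ref{harn}), $v\leq Cv(x)$ on $B(x,R/4)$. Theorem \ref{lip} then gives
$\osc_{B(x,1)}v\leq Cv(x)/R$. Apply Theorem A on $B(x,1)$ to $v-\inf_{B(x,1)}v+\epsilon$,
and let $\epsilon\to0$. $\Box$

\bigskip

Let $\Gamma$ be a closed group of isometries of $M$ with $\mathrm{diam}(M/\Gamma)\leq1$. It
is locally compact and acts properly. Fix any $o\in M$, define
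$\Gamma(r)=\{g\in\Gamma:|g|\leq r\}$ as before, and put $S=\Gamma(3)$. Approximating points
on a minimal geodesic by points of the orbit, we see that
\begin{equation}
\Gamma(k)\subset S^k\subset\Gamma(3k),\qquad k=1,2,\dots  \label{word}
\end{equation}
Let $dg$ be a left Haar measure and $\nu(r)$ the measure of $\Gamma(r)$. If (\ref{D}) holds,
then by taking a maximal $r$-separated subset of $\Gamma(\lambda r)o$ we find that
\begin{equation}
\Gamma(\lambda r)\text{ is covered by }C(K,\lambda)\text{ left translates of }\Gamma(r).
\label{cover}
\end{equation}

The next lemma follows a standard translation argument (compare \cite{CS}). We include the
proof because Theorem \ref{almost} requires a constant independent of $\Gamma$.

\begin{lem}
\label{poin} (a) If (\ref{D}) holds, then so does (\ref{P}), with a constant depending only
on $n,\kappa,K$.

(b) If $M$ is noncompact, there is $C$ such that $\Vert f\Vert_p\leq CR\Vert\nabla f\Vert_p$
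for all $R\geq1$ and $f\in W_0^{1,p}(B(o,R))$.
\end{lem}

\noindent\textbf{Proof of Lemma \ref{poin}:} Let $t=1$ in (a) and $t=p$ in (b). Put
\begin{equation*}
F(g)=(f)_{B(go,2)},\qquad E(g)=\left(|\nabla f|^t\right)_{B(go,5)}^{1/t}.
\end{equation*}
Buser's Poincar\'e inequality \cite[Section 5.6]{SC} and volume comparison give
\begin{equation}
\left(|f-F(g)|^t\right)_{B(go,2)}^{1/t}+|F(g\sigma)-F(g)|\leq C(n,\kappa,t)E(g),\qquad
\sigma\in S.  \label{loc}
\end{equation}
Given $y\in M$, choose $g_0$ with $d(y,g_0o)\leq1$. Then $y\in B(go,2)$ for all
$g\in g_0\Gamma(1/2)$, while $y\in B(go,5)$ only if $g\in g_0\Gamma(6)$.

(a) By (\ref{cover}), $\nu(\lambda r)\leq C(K,\lambda)\nu(r)$. So $\nu$ grows polynomially.
Hence $\Gamma$ is unimodular, for otherwise the measure of $\Gamma(1)\sigma^k$ would grow
exponentially in $k$ for some $\sigma$.

For radii $r\leq1$ use Buser's inequality. Let $r>1$ and $k=\lceil r\rceil+2$, and let $\bar F$
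be the mean of $F$ over $\Gamma(k)$. Each $h\in\Gamma(2k)$ is a product of $2k$ elements of
$S$. So (\ref{loc}) and right invariance give
\begin{equation*}
\int_{\Gamma(k)}|F(gh)-F(g)|\,dg\leq Ck\int_{\Gamma(7k)}E\,dg.
\end{equation*}
Integrating over $h\in\Gamma(2k)$ and dividing by $\nu(k)$, we obtain the same bound for
$\int_{\Gamma(k)}|F-\bar F|\,dg$. Therefore
\begin{align*}
\nu(1/2)\int_{B(o,r)}|f-\bar F|&\leq\int_{\Gamma(k)}\int_{B(go,2)}|f-\bar F|\,dg\\
&\leq CkV(o,2)\int_{\Gamma(7k)}E\,dg\leq Ck\,\nu(6)\int_{B(o,7k+5)}|\nabla f|.
\end{align*}
Since $\nu(6)\leq C\nu(1/2)$ and $o$ is arbitrary, this is (\ref{P}) with the ball on the right
enlarged by a fixed factor. On a doubling geodesic space the enlargement can be removed
\cite[Section 9]{HK}.

(b) By (\ref{loc}) and the observation after it,
\begin{equation*}
\Vert f\Vert_p\leq C\left(\Vert F\Vert_{L^p(\Gamma)}+\Vert E\Vert_{L^p(\Gamma)}\right),\qquad
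\Vert E\Vert_{L^p(\Gamma)}\leq C\Vert\nabla f\Vert_p.
\end{equation*}
If $\Gamma$ is not unimodular, right translation by some $\sigma\in S$ multiplies the norm of
$L^p(\Gamma)$ by a constant different from $1$. Then (\ref{loc}) gives
$\Vert F\Vert\leq C\Vert E\Vert$. If $\Gamma$ is unimodular, choose $h$ with
$2R+4<|h|\leq2R+7$. The functions $F$ and $F(\cdot\,h)$ have disjoint supports. By
(\ref{word}) and (\ref{loc}),
$\Vert F\Vert\leq\Vert F(\cdot\,h)-F\Vert\leq CR\Vert E\Vert$. $\Box$

\bigskip

To verify (G1)--(G3) we use the structure theory of groups of polynomial growth. The following
statement combines the existence of a maximal compact normal subgroup \cite{L2} with the
embedding theorem of \cite{L3}.

\medskip
\emph{Theorem B (Losert) Let $\Gamma$ be a compactly generated locally compact group of
polynomial growth. There are a simply connected nilpotent Lie group $N$, a compact group $L$ of
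automorphisms of $N$, and a continuous homomorphism $\Gamma\to N\rtimes L$ with compact kernel
and closed cocompact image.}
\medskip

\noindent\textbf{Proof of Theorem \ref{main}:} The Ricci curvature of $M$ is bounded below. If
$M$ is compact, (\ref{CY}) follows from Theorem A, because $v$ is constant when $R$ exceeds the
diameter. So let $M$ be noncompact, let $\Gamma$ be its full isometry group, and scale the
metric so that $\mathrm{diam}(M/\Gamma)\leq1$.

Suppose first that $M$ has polynomial growth. The set $\Gamma(r)$ is covered by at most
$V(o,r+1)/V(o,1)$ left translates of $\Gamma(2)$. So by (\ref{word}) Theorem B applies to
$\Gamma$. Identify $N$ with its Lie algebra $\mathfrak{n}$, of step $s$, and choose an
$L$-invariant inner product. Let $\mathfrak{m}_j$ be the orthogonal complement of the
$(j+1)$-st term of the lower central series in the $j$-th term. Then
$\mathfrak{n}=\bigoplus\mathfrak{m}_j$, and each $\mathfrak{m}_j$ is $L$-invariant. For the
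left invariant metric on $N$, Guivarc'h's estimates \cite{Gu} state that
\begin{equation*}
1+d_N(e,X)\asymp1+\max_j|X_j|^{1/j},\qquad\vol B_N(e,r)\asymp r^D\quad(r\geq1),
\end{equation*}
where $X_j$ is the component of $X$ in $\mathfrak{m}_j$ and $D=\sum j\dim\mathfrak{m}_j$.

The group $\Gamma$ acts properly and cocompactly by isometries on both $M$ and $N$. By the
\v{S}varc-Milnor lemma they are quasi-isometric. If $g\in\Gamma$ has image $(X,\ell)$, then
\begin{equation}
1+|g|\asymp1+\max_j|X_j|^{1/j}.  \label{qi}
\end{equation}
Comparing packing numbers gives $V(x,r)\asymp r^D$ for $r\geq1$. Together with volume
comparison this proves (\ref{D}), and Lemma \ref{poin} gives (\ref{P}).

Take $G=\Gamma$, and let $\Vert g\Vert$ be the operator norm of $\ell-\mathrm{id}$ on
$\mathfrak{n}$. It has the required properties because $L$ acts orthogonally, and (G1) and (G2)
are clear. For (G3), let $a_i\in G(\rho)\cap P(\delta)$ have images $(X^i,\ell_i)$. Give
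$\mathfrak{m}_j$ the weight $j$, and consider the $\mathfrak{m}_j$-component of the $N$-part of
$[a_1,\dots,a_{s+1}]$. By the Baker-Campbell-Hausdorff formula it is a polynomial of weighted
degree at most $j$ in the $X^i$. Its coefficients are polynomials in the entries of the
$\ell_i^{\pm1}$. They vanish when all $\ell_i=\mathrm{id}$, since $N$ has step $s$. So this
component is at most $C\delta(1+\rho)^j$ in norm, and (\ref{qi}) gives
\begin{equation*}
|[a_1,\dots,a_{s+1}]|\leq C(1+\delta^{1/s}\rho).
\end{equation*}
Thus (G3) holds, and (\ref{CY}) follows from Lemma \ref{point}.

Conversely, suppose that (\ref{CY}) holds with constant $C_0$. For $R\geq1$ let $v_R$ minimize
the $p$-energy among functions in $W_0^{1,p}(B(o,4R))$ equal to $1$ on $B(o,1)$. It is
$p$-superharmonic and positive in $B(o,4R)$, and $p$-harmonic outside $\overline{B(o,1)}$. Its
energy is at most that of $v_1$. By the comparison principle, $v_R\geq v_1\geq c>0$ on
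$\partial B(o,2)$.

If $2\leq t=d(o,x)\leq R$, then (\ref{CY}) on $B(x,t/2)$ gives
$|\nabla\log v_R|(x)\leq2C_0/t$. Integrating along minimal geodesics from $o$, we get
$v_R\geq cR^{-2C_0}$ on $B(o,R)\setminus B(o,2)$. By Lemma \ref{poin}(b),
\begin{equation*}
c^pR^{-2pC_0}\big(V(o,R)-V(o,2)\big)\leq\int v_R^p\leq CR^p.
\end{equation*}
So $M$ has polynomial growth. $\Box$

\bigskip

For Theorem \ref{almost} we need quantitative forms of Gromov's theorem. A finite symmetric
subset $W\ni e$ of a group is a \emph{$K$-approximate group} if $W^2\subset XW$ for a symmetric
set $X$ with $\#X\leq K$.

\medskip
\emph{Theorem C (Theorem 1.6 of \cite{BGT}) For each $K$ there are integers $k_0,s$ with the
following property. If $W$ is a $K$-approximate group, there are a subgroup $G$ and a finite
normal subgroup $H$ of $G$ such that $W$ is covered by $k_0$ left cosets of $G$, $H\subset W^4$,
and $G/H$ is nilpotent of step at most $s$.}

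\medskip
\emph{Theorem D (Theorem 1.1 of \cite{BT}) For each $K$ there are $m_0,\theta$ with the following
property. If $S\ni e$ is a finite symmetric subset of a group and $\#S^{2m+1}\leq K\#S^m$ for
some $m\geq m_0$, then $\#S^{jl}\leq\theta^j\#S^l$ for all integers $l\geq m$ and $j\geq1$.}
\medskip

\noindent\textbf{Proof of Theorem \ref{almost}:} By lifting $v$, it is enough to treat the
universal covering $M$. Let $\Gamma$ be its deck group, with the counting measure. Scale so that
$\mathrm{diam}(M_0)=1$. Using a Dirichlet fundamental domain centred at an arbitrary point $o$, we
have for $r>1$
\begin{equation}
\nu(r-1)\vol M_0\leq V(o,r)\leq\nu(r+1)\vol M_0.  \label{vol}
\end{equation}
Put $K_0=(2e)^n$, $m=\max\{2,m_0(K_0^4)\}$ and $\varepsilon(n)=(8m)^{-2}$. By volume comparison,
$V(o,2r)\leq K_0V(o,r)$ for $r\leq8m$. Hence (\ref{word}) and (\ref{vol}) give
\begin{equation*}
\frac{\#S^{2m+1}}{\#S^m}\leq\frac{V(o,6m+4)}{V(o,m-1)}\leq K_0^4.
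\end{equation*}
For $r>8m$ let $l=\lfloor(r-1)/3\rfloor$. Then $l\geq m$ and $2r+1\leq11l$. By Theorem D,
\begin{equation*}
\frac{V(o,2r)}{V(o,r)}\leq\frac{\#S^{11l}}{\#S^l}\leq\theta^{11}.
\end{equation*}
So (\ref{D}) holds with a constant depending only on $n$. By Lemma \ref{poin} the same is true
of (\ref{P}).

By (\ref{word}) and (\ref{cover}), every power $S^l$ is a $K_1$-approximate group, where
$K_1=K_1(n)$. Let $k_0,s$ be the integers of Theorem C for $K_1$, and apply that theorem to
$W=S^{k_0}$. The sets $S^iG$, $i\geq0$, increase strictly until they equal $\Gamma$, and
$S^{k_0}G$ consists of at most $k_0$ cosets. Hence $\Gamma=S^{k_0}G$, and taking inverses gives
$\Gamma=GS^{k_0}$. Thus every point of $M$ is within distance $3k_0+1$ of $Go$. Moreover, all
$(s+1)$-fold commutators in $G$ lie in $H\subset\Gamma(12k_0)$.

Therefore (G1)--(G3) hold with $\Vert\cdot\Vert\equiv0$, and with constants depending only on
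$n$. Lemma \ref{point} completes the proof. $\Box$

\end{document}
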